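\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof: }}{\hfill$\Box$\end{trivlist}}

\newcommand{\Rb}{{\bf R}}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf\Large The spectral minimal $3$-partitions\\ of all rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the spectral minimal $3$-partitions of every rectangle. They are
known to be nodal when the ratio $\ep$ of the sides is at most $\sqrt{3/8}$.
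For $\sqrt{3/8}<\ep<1$ we prove that there are exactly two of them. Each is
symmetric with respect to the short axis and has a single triple point, which
moves monotonically from the boundary to the center as $\ep$ increases. For the
square the minimal partitions form a circle. This proves, without any assumption
of symmetry or topology, the conjectures made by Bonnaillie-No\"el, Helffer and
Hoffmann-Ostenhof in \cite{BHH}. The proof rests on an intertwining of the
Aharonov-Bohm Hamiltonian with two Schr\"odinger operators and on a
topological study of its third eigenvalue as a function of the pole.
\end{abstract}

\section{Introduction}
We continue the analysis, begun in \cite{HHOT,BHH}, of the minimal
$3$-partitions of the rectangle
$$
\Rb=\;]-\tfrac{\pi\ep}2,\tfrac{\pi\ep}2[\;\times\;]-\tfrac\pi2,\tfrac\pi2[\;,
\qquad 0<\ep\le1\,.
$$
If $\la(D)$ denotes the first Dirichlet eigenvalue of $D$, the problem is to find
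the families $\mathcal D=(D_1,D_2,D_3)$ of disjoint subdomains of $\Rb$ which realize
\begin{equation}
\mathfrak L_3(\Rb)=\inf_{\mathcal D}\ \max_i\la(D_i)\,.
\end{equation}

For $\ep\le\ep_0:=\sqrt{3/8}$ the minimal partitions are nodal \cite{HHOT}. For
$\ep>\ep_0$ they are not. The computations of \cite{BHV,BHH}, made under an
assumption of symmetry, led Bonnaillie-No\"el, Helffer and Hoffmann-Ostenhof to the
following conjectures \cite[\S4 and \S6]{BHH}. The minimal partition should consist
of a segment of the axis $\{y=0\}$ and two symmetric arcs. Its triple point should
travel monotonically from the boundary to the center as $\ep$ goes from $\ep_0$ to
$1$. It should tend to a nodal partition as $\ep\downarrow\ep_0$. For the square,
their isospectrality theorem suggested a continuum of minimal partitions,
which was explored numerically in \cite{BH}.

Few non nodal minimal partitions have been identified. For three cells, the sphere
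was treated by Helffer, Hoffmann-Ostenhof and Terracini \cite{HHOT2} and the disk,
recently, by Sundqvist \cite{Su}. Zhang \cite{Zh} has obtained the
hexagonal asymptotics for a large number of cells. In these results the optimal
cells are explicit and congruent, which is not the case for the rectangle. For
general domains, there is a criterion of local stability \cite{BCCKM} and a
criterion of minimality within a homology class \cite{BCCM}; neither gives a
comparison with all partitions. We refer to \cite{BH2} for a survey.

Here we prove all of the above conjectures. For $|t|<\frac{\pi\ep}2$, let $E_x(t)$
and $E_y(t)$ be the ground state energies of
$$
-\Delta+\frac{2}{\ep^2\cos^2(x/\ep)}\qquad\mbox{and}\qquad-\Delta+\frac2{\cos^2y}
$$
in $\Rb\cap\{y>0\}$, with the Neumann condition on
$]t,\frac{\pi\ep}2[\,\times\{0\}$ and the Dirichlet condition elsewhere.

\begin{theorem}\label{main}~\\
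Let $\ep_0<\ep\le1$. The equation $E_x(t)=E_y(-t)$ has a unique solution
$t=x_0(\ep)$, and
$$
\mathfrak L_3(\Rb)=E_x(x_0(\ep))\,.
$$
This number is the third eigenvalue of the Aharonov-Bohm Hamiltonian with flux
$\frac12$ at $(x_0(\ep),0)$.
\begin{enumerate}
\item If $\ep<1$, there are exactly two minimal $3$-partitions, exchanged by
$x\mapsto-x$. The boundary set of one of them is the union of
$[-\frac{\pi\ep}2,x_0(\ep)]\times\{0\}$ and of two arcs, symmetric with respect to
$\{y=0\}$, which join $(x_0(\ep),0)$ to $\pa\Rb$.
\item If $\ep=1$, then $x_0=0$ and the eigenvalue is double. The minimal
$3$-partitions are exactly the nodal partitions of its real eigenfunctions.
\item The rescaled abscissa $x_0(\ep)/\ep$ is analytic and increases strictly from
$-\frac\pi2$ to $0$. As $\ep\downarrow\ep_0$, the partition described in 1 converges in
measure to the nodal partition of
\begin{equation}\label{philim}
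\varphi=2\cos\frac x{\ep_0}\,\cos3y+\sin\frac{2x}{\ep_0}\,\cos y\,.
\end{equation}
\end{enumerate}
\end{theorem}

The proof has two parts. An Aharonov-Bohm eigenfunction with a triple point at the
pole can be differentiated without leaving the energy space. By a Darboux
transformation it becomes a \emph{ground state} of another operator. Along a level
curve of this ground state energy, and within a quadrant, the Aharonov-Bohm
eigenvalues can cross the level in one direction only. Together with a
continuation in $\ep$, this locates all triple points of low energy.

These triple points are the critical points of the third eigenvalue as a function
of the pole. In the second part we deduce that a certain superlevel set of this
function is connected, and we show that it cannot avoid the boundary set of a minimal
partition.

The paper is organized as follows:\\
Section~\ref{s2} recalls the facts we need on minimal partitions.\\
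Section~\ref{s3} introduces the Aharonov-Bohm Hamiltonians and the intertwining.\\
The symmetric candidate is constructed in Section~\ref{s4}, and in
Section~\ref{s5} we show that there is no other triple point of lower or equal energy.\\
Section~\ref{s6} contains the comparison with arbitrary partitions, and
Section~\ref{s7} treats the two ends $\ep=1$ and $\ep=\ep_0$.

\section{Definitions, notation and known results}\label{s2}
A $k$-partition $\mathcal D$ of $\Rb$ is a family of $k$ disjoint nonempty open
connected subsets $D_i$. Its boundary set is
$N(\mathcal D)=\overline{\bigcup_i\pa D_i\cap\Rb}$. We call it \textbf{regular} if
$\bigcup_iD_i=\Rb\setminus N(\mathcal D)$ and $N(\mathcal D)$ is a finite union of
smooth arcs, at least three of which meet at each interior vertex. It is
\textbf{bipartite} if the cells can be colored with two colors so that cells
sharing an arc have different colors.

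\begin{theorem}[\cite{CTV,HHOT}]\label{reg}~\\
Minimal $k$-partitions exist, and each has a regular representative. A bipartite
minimal $k$-partition is the nodal partition of an eigenfunction associated with the
$k$-th Dirichlet eigenvalue.
\end{theorem}

Minimal partitions are always identified with their regular representatives. The
next result is used only to exclude cells with holes.

\begin{theorem}[\cite{HH}, see also \cite{BH2}]\label{magn}~\\
A minimal $k$-partition of a simply connected domain is the nodal partition of an
eigenfunction associated with the $k$-th eigenvalue of the Aharonov-Bohm Hamiltonian
having flux $\frac12$ at each interior vertex of odd degree.
\end{theorem}

From now on $\ep_0\le\ep\le1$ and $\alpha=1/\ep$. The Dirichlet eigenvalues of $\Rb$
are $\la_{m,n}=m^2\alpha^2+n^2$. Since $1\le\alpha^2\le\frac83$,
\begin{equation}\label{order}
\la_{1,1}<\la_{1,2}\le\la_{2,1}\le\la_{1,3}\le\la_{3,1}\,,\qquad
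\la_{2,1}<\la_{2,2}<\min(\la_{1,4},\la_{3,1})\,.
\end{equation}
We have $\la_{1,2}=\la_{2,1}$ only for $\ep=1$, and $\la_{2,1}=\la_{1,3}$ only for
$\ep=\ep_0$.

\section{Aharonov-Bohm Hamiltonians and intertwining}\label{s3}
\subsection{Basic material}
Let $X\in\Rb$ and let $z=re^{i\theta}$ be the complex coordinate centered at $X$. A
\textbf{section} is a real function on the double covering of $\Rb\setminus\{X\}$
which changes sign from one sheet to the other. Multiplication by $e^{i\theta/2}$
identifies sections with the $K$-real functions of \cite{HHOO,BHH}, and $-\Delta$
with the Aharonov-Bohm operator of flux $\frac12$. The product of two sections is an
ordinary function. For $j,k\in\{0,1\}$ we denote by $H^{jk}_X$ the Friedrichs
extension of
\begin{equation}
-\Delta+jV_1+kV_2\,,\qquad V_1=\frac{2\alpha^2}{\cos^2\alpha x}\,,\quad
V_2=\frac2{\cos^2y}\,,
\end{equation}
from smooth sections with compact support. By Hardy's inequality the four operators
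have the same form domain. We write $H_X=H_X^{00}$, and we denote by $\la_n(X)$ and
$\mu_n(X)$ the eigenvalues of $H_X$ and of $H^{10}_X$.

Without a pole, the spectrum of $-\Delta+jV_1+kV_2$ is $\{\la_{m,n}:m>j,\ n>k\}$
\cite{Cr}, and the ground state is $\phi_{jk}=\cos^{1+j}\alpha x\,\cos^{1+k}y$. Since the
modulus of a section is an ordinary function,
\begin{equation}\label{dia}
H^{11}_X\ge\la_{2,2}\,.
\end{equation}

Let $u$ be an eigenfunction of $H_X^{jk}$. Away from $X$, the quotient $u/\phi_{jk}$
is a zonal solution, of finite energy, of a Helmholtz equation on a product of spheres
of dimensions $3+2j$ and $3+2k$. Hence it extends smoothly and evenly across
$\pa\Rb$, corners included. Near $X$, $u$ is an odd analytic function of $z^{1/2}$, so
that
\begin{equation}\label{exp}
u=\Re\big(\gamma(u)\,z^{1/2}+c(u)\,z^{3/2}\big)+O(r^{5/2})\,,
\end{equation}
and this expansion can be differentiated. An odd number of nodal arcs end at $X$: one if
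$\gamma(u)\neq0$, and at least three otherwise.

\begin{definition}~\\
We call $(X,\la)$ a \textbf{junction} if $H_X$ has an eigenfunction $u$ with
eigenvalue $\la$ and $\gamma(u)=0$.
\end{definition}

The eigenvalues are continuous in $\ep$ and in $X\in\overline\Rb$, if on $\pa\Rb$ they
are defined as the eigenvalues without pole \cite{BNNT,Le}. If $X_n\to Y$, normalized
eigenfunctions converge along subsequences, in $L^2$ and, after division by
$\phi_{jk}$, smoothly on $\overline\Rb\setminus\{Y\}$. If $Y\in\Rb$, the coefficients
in \eqref{exp} converge too. The argument is the same with the potentials or within a
symmetry class. Compactly supported test functions give the upper bounds. The lower
bounds hold because the moduli of the eigenfunctions are bounded in $H_0^1(\Rb)$ and a
point has zero capacity.

We shall use Green's formula in the following form. Let $H^{jk}_Xu=\la u$, and let $f$ be a
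section satisfying the boundary condition, with $f=\Re(sz^{-1/2})+O(r^{1/2})$ and
the corresponding expansion of $\nabla f$. Then
\begin{equation}\label{green}
\begin{split}
\int_\Rb u\,(-\Delta+jV_1+kV_2-\la)f&=\lim_{\delta\to0}\int_{r=\delta}(u\,\pa_rf-f\,\pa_ru)\\
&=-\pi\Re\big(s\,\gamma(u)\big)\,.
\end{split}
\end{equation}

\subsection{Moving the pole}
Pull back by diffeomorphisms which are translations near the pole and dilations in
$x$ near $\pa\Rb$. The quadratic forms then depend analytically on $(X,\ep)$, and analytic
perturbation theory applies \cite{Ka}. Let $u$ be a normalized analytic branch of
eigenfunctions along an analytic path of poles. Its derivative at a fixed point of $\Rb$ is
\begin{equation}\label{udot}
\dot u=\Re\Big(-\tfrac12\gamma\dot X\,z^{-1/2}
+\big(\dot\gamma-\tfrac32c\,\dot X\big)z^{1/2}\Big)+O(r^{3/2})\,,
\end{equation}
where $\dot X$ is regarded as a complex number. So \eqref{green} gives the known formula
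(see \cite{NT,BNNT,AN})
\begin{equation}\label{der}
\dot\la=\tfrac\pi2\Re\big(\gamma(u)^2\dot X\big)\,.
\end{equation}
In the same way, the first order splitting of a multiple eigenvalue is given by the
quadratic form on the right of \eqref{der}.

\begin{lemma}\label{local}~\\
Let $\la$ be an eigenvalue of $H_X^{jk}$ such that $\gamma$ does not vanish on any of its
eigenfunctions. Then either $\la$ is simple and has a nonzero gradient at $X$, or it is
double. In the second case the lower of the two eigenvalues has a strict local maximum
at $X$, and the upper one a strict local minimum.
\end{lemma}
\begin{proof}
The map $\gamma$ is injective from the eigenspace to $\mathbb C$. If it is bijective,
the form in \eqref{der} has signature $(1,1)$ for every $\dot X\ne0$.
\end{proof}

\subsection{The intertwining}
We introduce the classical Darboux operators \cite{Cr}
$$
A_x=\pa_x+\alpha\tan\alpha x\,,\qquad A_y=\pa_y+\tan y\,,
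$$
and their formal adjoints. They satisfy
\begin{equation}\label{fact}
A_x^*A_x=-\pa_x^2-\alpha^2\,,\qquad A_xA_x^*=-\pa_x^2+V_1-\alpha^2\,,
\end{equation}
and similarly in $y$. Hence $A_x$ maps solutions of the eigenvalue equation of $H_X^{0k}$
to solutions of that of $H_X^{1k}$, and $A_x^*$ maps them back. Both respect the boundary
behavior, namely $\phi_{jk}$ times a smooth even function. The same holds for $A_y$ and
the second index. At the pole,
\begin{equation}\label{Aexp}
\begin{split}
A_xu&=\Re\big(\tfrac12\gamma z^{-1/2}+(\tfrac32c+\beta_1\gamma)z^{1/2}\big)+O(r^{3/2})\,,\\
A_yu&=\Re\big(\tfrac i2\gamma z^{-1/2}+(\tfrac{3i}2c+\beta_2\gamma)z^{1/2}\big)+O(r^{3/2})\,,
\end{split}
\end{equation}
where $\beta_1,\beta_2$ are the values of $\alpha\tan\alpha x$ and $\tan y$ at $X$.

\begin{lemma}\label{ladder}\
\begin{enumerate}
\item If $H_Xu=\la u$, $u\neq0$ and $\gamma(u)=0$, then $A_xu$ and $A_yu$ are eigenfunctions of
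$H^{10}_X$ and $H_X^{01}$ with the eigenvalue $\la$. Moreover $\gamma(A_xu)=\frac32c(u)$
and $\gamma(A_yu)=\frac{3i}2c(u)$.
\item Every eigenfunction of $H_X^{10}$ or $H_X^{01}$ with eigenvalue less than
$\la_{2,2}$ has $\gamma\ne0$.
\item If $H_Xv=\nu v$ and $H^{10}_Xp=\mu p$, then
\begin{equation}\label{pair}
\tfrac\pi2\Re\big(\gamma(v)\gamma(p)\big)=(\mu-\nu)\int_\Rb p\,A_xv\,.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
If $\gamma(u)=0$, then $A_xu$ has finite energy by \eqref{Aexp}. It is not zero.
Otherwise $u/\cos\alpha x$ would be locally a function of $y$ alone, and could not change
sign around $X$. The same holds for $A_yu$, and 1 follows. By the same argument, an
eigenfunction as in 2 with $\gamma=0$ would be mapped by $A_y$ or $A_x$ to an
eigenfunction of $H_X^{11}$, against \eqref{dia}. For 3, apply \eqref{green} to $p$ and
$f=A_xv$.
\end{proof}

In particular $c(u)\ne0$ at a junction with $\la<\la_{2,2}$, so exactly three nodal arcs
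meet at $X$.

\begin{lemma}\label{ift}~\\
Let $(X,\la)$ be a junction, where $\la<\la_{2,2}$ is simple. For each $\ep'$ close to
$\ep$ there is exactly one junction in a fixed small neighborhood of $(X,\la)$, and it
depends continuously on $\ep'$.
\end{lemma}
\begin{proof}
Move the pole. By \eqref{der} and \eqref{udot}, $\dot\la=0$ and $\dot u$ has finite energy.
Hence $\dot u$ is a multiple of $u$, and \eqref{udot} gives $\dot\gamma=\frac32c(u)\dot X$.
The implicit function theorem thus applies to the equation $\gamma=0$.
\end{proof}

\section{The symmetric candidate}\label{s4}
Let $X=(t,0)$ and cut $\Rb$ along the axis to the left of $X$. As in \cite[\S5]{BHH}, a
section splits into an even and an odd part with respect to $y$. On even sections,
$H_X^{jk}$ is the mixed problem in $\Rb\cap\{y>0\}$ with the Neumann condition on
$\{x>t,\ y=0\}$, and $\gamma$ is real. We denote its eigenvalues by $e_n^{jk}(t)$. On odd
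sections the eigenvalues are $e_n^{jk}(-t)$, and $\gamma$ is imaginary.

Each $e_n^{jk}$ is increasing, and strictly so by unique continuation. It goes from the
$n$-th even to the $n$-th odd eigenvalue without pole. We have $E_x=e_1^{10}$ and
$E_y=e_1^{01}$, and we write $e_n=e_n^{00}$. By \eqref{order},
\begin{equation}\label{ranges}
\begin{gathered}
e_1<\la_{1,2}\,,\qquad e_2>\la_{2,1}\,,\qquad e_3>\la_{1,3}\,,\qquad
e_2^{10},\,e_2^{01}>\la_{2,2}\,,\\
E_x\mbox{ has range }]\la_{2,1},\la_{2,2}[\,,\qquad
E_y\mbox{ has range }]\la_{1,2},\la_{1,3}[\,.
\end{gathered}
\end{equation}
In particular
\begin{equation}\label{axis}
\la_2((t,0))<\la_{1,2}\quad\mbox{and}\quad\la_3((t,0))=e_2(t)\qquad\mbox{for }t\le0\,.
\end{equation}

Let $\ep>\ep_0$. Since $\la_{2,1}<\la_{1,3}$, the function $E_x(t)-E_y(-t)$ has exactly one
zero $x_0=x_0(\ep)$. We put
\begin{equation}\label{star}
X_*=(x_0,0)\,,\qquad\la_*=E_x(x_0)\in\;]\la_{2,1},\min(\la_{1,3},\la_{2,2})[\,.
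\end{equation}

\begin{proposition}\label{cand}~\\
Let $\ep>\ep_0$. Then $(X_*,\la_*)$ is the only junction on $\{y=0\}$ with an even
eigenfunction and with energy less than $\la_{2,2}$. We have $\la_*=e_2(x_0)$. The eigenfunction has three
nodal domains, arranged as in Theorem~\ref{main}.1. Consequently $\mathfrak L_3(\Rb)\le\la_*$.
\end{proposition}
\begin{proof}
At such a junction $((t,0),\la)$, the section $A_xu$ is even and $A_yu$ is odd. So
$\la=E_x(t)=E_y(-t)$ by Lemma~\ref{ladder} and \eqref{ranges}.

Conversely, let $p$ be the even eigenfunction of $H^{10}_{X_*}$ and $q$ the odd
eigenfunction of $H^{01}_{X_*}$ with the eigenvalue $\la_*$. We take $p>0$ and, using
Lemma~\ref{ladder}.2, $\gamma(q)=i\gamma(p)$. The terms in $z^{-1/2}$ then cancel in
$$
A_yp-A_xq\qquad\mbox{and in}\qquad u=A_x^*p+A_y^*q\,.
$$
The first section therefore vanishes by \eqref{dia}, and the second satisfies
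$H_{X_*}u=\la_*u$. Moreover
\begin{equation}\label{Au}
A_xu=(A_xA_x^*+A_y^*A_y)\,p=(\la_*-\la_{1,1})\,p\,.
\end{equation}
Hence $u\ne0$ and $\gamma(u)=0$. As $u$ is even, \eqref{ranges} and \eqref{star} give
$\la_*=e_2(x_0)$.

Thus $u$ has two nodal domains in the upper half of $\Rb$. By \eqref{Au},
$\pa_x(u/\cos\alpha x)>0$ there, and also on the Neumann segment. So $u>0$ on this
segment, and the nodal arc leaving $X_*$ is a graph over the $y$-axis which ends on $\pa\Rb$.
After reflection, the positive domain gives one cell and the negative domain gives two.
\end{proof}

\begin{proposition}\label{motion}~\\
The function $\tau=x_0(\ep)/\ep$ is analytic on $]\ep_0,1]$, has a positive derivative, and
vanishes at $\ep=1$.
\end{proposition}
\begin{proof}
For the square, $E_x(0)$ and $E_y(0)$ are the ground state energies of $H_0^{10}$ and
$H_0^{01}$. These are conjugate by a rotation, so $x_0(1)=0$. By \eqref{der} and
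Lemma~\ref{ladder}.2, $E_x'(x_0)$ and $E_y'(-x_0)$ are positive. Hence $x_0$ is analytic.

After the dilation $x=\ep x'$, the operators $\ep^2H_X^{j0}$ depend on $\ep$ only through
$-\ep^2\pa_y^2$ and the position $\tau$ of the pole. We differentiate the identity
$\ep^2E_x(x_0)=\ep^2e_2(x_0)$ with respect to $\ep^2$. Since $e_2'(x_0)=0$ by \eqref{der}, we
get, with $p=A_xu$,
$$
\ep^3E_x'(x_0)\,\frac{d\tau}{d(\ep^2)}
=\frac{\|\pa_yu\|^2}{\|u\|^2}-\frac{\|\pa_yp\|^2}{\|p\|^2}
=\frac{\|A_x^*p\|^2}{\|p\|^2}-\frac{\|p\|^2}{\|u\|^2}\,.
$$
The second equality comes from \eqref{fact}, which gives
\begin{align*}
\|\pa_yu\|^2+\|A_xu\|^2&=(\la_*-\alpha^2)\|u\|^2\,,\\
\|\pa_yp\|^2+\|A_x^*p\|^2&=(\la_*-\alpha^2)\|p\|^2\,.
\end{align*}
Now $\|p\|^2=\langle A_x^*p,u\rangle<\|A_x^*p\|\,\|u\|$. The inequality is strict because
$A_x^*p$ is unbounded and $u$ is bounded.
\end{proof}

Since $\la_3(0)=\la_4(0)=e_2(0)$ and $\mu_1(0)=E_x(0)$, we obtain $\la_*=\la_3(X_*)$ and
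\begin{equation}\label{center}
\la_*\le\la_3(0)=\la_4(0)\,,\qquad\la_*\le\mu_1(0)<\la_{2,2}\,.
\end{equation}
Both inequalities for $\la_*$ are strict if $\ep<1$ and are equalities if $\ep=1$.

\section{Junctions of low energy}\label{s5}
This section is devoted to the following result.

\begin{theorem}\label{junc}~\\
For $\ep_0<\ep\le1$, the only junctions with $\la\le\la_*$ are $(\pm X_*,\la_*)$.
\end{theorem}

\subsection{The ground state of $H^{10}_X$}
\begin{lemma}\label{mono}~\\
For $X=(a,b)\ne0$, the eigenvalue $\mu_1(X)$ is simple. We have $a\,\pa_a\mu_1<0$ if $a\ne0$,
and $b\,\pa_b\mu_1<0$ if $b\ne0$. The same holds for the ground state energy of $H_X^{01}$.
\end{lemma}
\begin{proof}
We adapt polarization (see \cite{BS}) to sections. Suppose that $a<0$; the other cases are
identical. Let $V$ be the potential, $\sigma$ the reflection in $\{x=a\}$, and $\Rb_-$, $\Rb_+$
the parts of $\Rb$ to the left and to the right of this line. Then
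$\sigma\Rb_-\subsetneq\Rb_+$, and $V\ge V\circ\sigma$ in $\Rb_-$. We cut $\Rb$ along the
vertical ray above $X$. For a ground state $p$, put $w_\pm=p\circ\sigma\pm p$ in $\Rb_-$. Then
$w_+$ vanishes on the upper ray and $w_-$ on the lower ray. Define $p^*$ by
$$
p^*=\tfrac12(|w_+|-|w_-|)\,,\qquad p^*\circ\sigma=\tfrac12(|w_+|+|w_-|)\qquad\mbox{in }\Rb_-\,,
$$
and by $p^*=|p|$ in the rest of $\Rb$. This is a section in the form domain, with the same norm
and the same Dirichlet integral as $p$. In $\Rb_-$, $|p^*|$ is the smaller and $p^*\circ\sigma$
the larger of $|p|$ and $|p\circ\sigma|$. So the potential energy has not increased, and $p^*$
is a ground state. By unique continuation $p=\pm p^*$.

Every ground state therefore has a strict sign in $\Rb_+$, which proves simplicity. Take $p=p^*$.
Then $w_\pm\ge0$, $w_\pm\not\equiv0$, and, with $\mu$ the eigenvalue,
$$
(-\Delta+V-\mu)\,w_\pm=(V-V\circ\sigma)\,p\circ\sigma\ge0\,.
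$$
Each of $w_\pm$ satisfies the Neumann condition on the other ray. After even reflection in that
ray it becomes, in the variable $z^{1/2}$, a positive supersolution in a half-disk which vanishes on
the diameter. By Hopf's lemma, $w_\pm(X-r)\ge Cr^{1/2}$ with $C>0$. Since
$$
(w_+w_-)(X-r)=p(X+r)^2-p(X-r)^2=r\Re\gamma(p)^2+O(r^2)\,,
$$
we get $\Re\gamma(p)^2>0$, and we conclude by \eqref{der}.
\end{proof}

\begin{lemma}\label{ground}~\\
A junction with $\la\le\la_*$ satisfies $\la=\mu_1(X)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{ladder}.1 and \eqref{center}, it is enough to show that $\mu_2(X)>\mu_1(0)$ for
$X\ne0$. Suppose not. Since $\mu_2=\la_{2,2}$ on $\pa\Rb$ and $\mu_2(0)\ge\mu_1(0)$, the function
$\mu_2$ attains its minimum at some interior point $X\ne0$. There $\mu_1<\mu_2<\la_{2,2}$. This
contradicts Lemmas~\ref{ladder}.2 and~\ref{local}.
\end{proof}

We can already prove Theorem~\ref{junc} for the square. At a junction with $\la\le\la_*$, both
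$A_xu$ and $A_yu$ are ground states, by Lemma~\ref{ground} and symmetry. If $X\neq0$, the gradients of
the two ground state energies are opposite, because $\gamma(A_yu)^2=-\gamma(A_xu)^2$. This
contradicts Lemma~\ref{mono}. So $X=0$ and $\la=\mu_1(0)=\la_*$.

\subsection{Crossings along a level curve}
Let $\la_{2,1}<\la<\mu_1(0)$. By Lemma~\ref{mono}, the set
$$
\Gamma_\la=\{X=(a,b)\;:\;a\le0\le b,\ \mu_1(X)=\la\}
$$
is a compact analytic arc in $\Rb$. We orient it from the $x$-axis to the $y$-axis. Along
$\Gamma_\la$, the eigenvalues of $H_X$ can be arranged in analytic branches.

\begin{lemma}\label{flow}~\\
If a branch is $\le\la$, respectively $<\la$, at a point of $\Gamma_\la$, it remains so at all
later points. If it equals $\la$ at two points, then $(X,\la)$ is a junction for every $X$
between them.
\end{lemma}
\begin{proof}
Let $p$ be the normalized ground state of $H_X^{10}$ and write
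$\gamma(p)^2=\omega=|\omega|e^{i\vartheta}$. By \eqref{der} and Lemma~\ref{mono},
$0<\vartheta<\frac\pi2$ except at the endpoints, and $\Gamma_\la$ can be parametrized by
$\dot X=i\bar\omega$. Let $\nu$ be a branch, $v$ its normalized eigenfunction, and
$\gamma(v)\gamma(p)=\xi+i\eta$. Then \eqref{der} gives
$$
\tfrac2\pi\,\dot\nu=\Re\big((\xi+i\eta)^2\,ie^{-2i\vartheta}\big)
=-\eta^2\sin2\vartheta+\xi\,(\xi\sin2\vartheta-2\eta\cos2\vartheta)\,.
$$
By \eqref{pair}, $\xi$ is the product of $\nu-\la$ and a continuous function. Hence
$$
\dot\nu=h\,(\nu-\la)-\tfrac\pi2\,\eta^2\sin2\vartheta
$$
with $h$ continuous, and $e^{-\int h}(\nu-\la)$ is nonincreasing. If it vanishes on an
interval, then $\xi=\eta=0$ there, that is, $\gamma(v)=0$.
\end{proof}

\begin{proposition}\label{simple}~\\
Let $\ep_0<\ep<1$ and let $(X,\la)$ be a junction with $\la\le\la_*$. Then $\la=\la_3(X)$, and
this eigenvalue is simple. If $\la=\la_*$, or if $X$ lies on $\{y=0\}$, then
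$(X,\la)=(\pm X_*,\la_*)$.
\end{proposition}
\begin{proof}
By Lemmas~\ref{mono} and~\ref{ground}, \eqref{center} and symmetry, we may assume that
$X\in\Gamma_\la$. At the initial point of $\Gamma_\la$, two eigenvalues are less than $\la$, by
\eqref{axis}.

At the final point, we split the operator into two mixed problems by the reflection in $\{x=0\}$.
The one with the shorter Dirichlet segment has its third eigenvalue at least $\la_{1,3}>\la_*$. The
other has its second eigenvalue at least equal to its value for $X=0$, which is
$\la_3(0)>\la_*$. So at most three eigenvalues are $\le\la$ at the final point.

By Lemma~\ref{flow}, $\la_2<\la<\la_4$ on the whole of $\Gamma_\la$. This proves the first assertion. If
$\la=\la_*$, the arc starts at $X_*$, and the third branch equals $\la$ at $X_*$ and at $X$. Simple
junctions are isolated by Lemma~\ref{ift}, so $X=X_*$ by Lemma~\ref{flow}. If $X$ lies on
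$\{y=0\}$, the eigenfunction is even by \eqref{axis}, and Proposition~\ref{cand} applies.
\end{proof}

\subsection{Junctions near the boundary}
Let $M$ be the midpoint of the left side of $\Rb$.

\begin{lemma}\label{bdry}~\\
Let $\ep_n\to\ep\in[\ep_0,1[$, and let $(X_n,\la^{(n)})$ be junctions for $\ep_n$. Suppose that
$X_n=(a_n,b_n)\to Y\in\pa\Rb$, $a_n\le0\le b_n$, and $\la^{(n)}\to\la_{2,1}$. Then $\ep=\ep_0$ and
$Y=M$. The eigenfunctions $u_n$, suitably normalized, converge to the function $\varphi$ of
\eqref{philim}, and $b_n=0$ for large $n$.
\end{lemma}
\begin{proof}
Along a subsequence, $u_n/\phi_{00}$ converges smoothly away from $Y$ to
$$
\psi=C_1(1-4\sin^2y)+2C_2\sin\alpha x\not\equiv0\,,
$$
where $C_1=0$ unless $\ep=\ep_0$. Let $B$ be a disk centered at $Y$, so small that it cannot
contain a nodal domain of $u_n$. In $B$, the nodal set has no cycle and no arc with both ends on
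$\pa\Rb$. Of the three nodal branches issued from $X_n$, at least two therefore reach distinct points
of $\pa B\cap\Rb$. So $\psi$ has at least two zeros on the closure of this arc, counted with
multiplicity, for every small $B$.

Hence $\psi(Y)=0$. If $Y$ were a corner, we would have $C_1C_2\neq0$. Then $\psi$ would be a
nondegenerate diagonal quadratic form to leading order, with at most one zero on the arc. So $Y$ lies
on a side, and the tangential derivative of $\psi$ vanishes at $Y$. These conditions give $Y=M$ and
$C_1=2C_2$. Thus $\ep=\ep_0$, and we can normalize so that $u_n\to\varphi$.

Suppose that $b_n>0$ along a subsequence. We cut horizontally to the left of $X_n$ and put
$$
w_n(x,y)=\frac{u_n(x,b_n+y)-u_n(x,b_n-y)}{2b_n}\,,\qquad0<y<\tfrac\pi2-b_n\,.
$$
This is a solution of the Helmholtz equation which vanishes on the vertical sides. On $\{y=0\}$ it
satisfies the Neumann condition for $x<a_n$ and the Dirichlet condition for $x>a_n$. Its values on the
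top side converge smoothly to $\pa_y\varphi(\cdot,\frac\pi2)$. The first two eigenvalues of this mixed
problem tend to $\la_{1,2}<\la_{2,1}$ and $\la_{2,2}>\la_{2,1}$. The problem is therefore uniformly
invertible, and $w_n\to\pa_y\varphi$, smoothly away from $M$.

Near $M$ we have $\pa_y\varphi=(-16+o(1))\,y\cos\alpha x$. So $w_n\le0$ on a small fixed quarter circle
around $M$. The positive part of $w_n$ inside this quarter circle vanishes, since otherwise its Rayleigh
quotient would be $\la^{(n)}$. But $w_n$ is a nonzero odd section with $\gamma=0$. Its leading term at
the pole is a multiple of $r^{k/2}\sin\frac{k\theta}2$ with $k\ge3$, which changes sign for
$0<\theta<\pi$. This is a contradiction.
\end{proof}

\subsection{End of the proof of Theorem~\ref{junc}}
By Proposition~\ref{simple}, it remains to show that the set $I$ of those $\ep\in\,]\ep_0,1[$ which admit a
junction with $\la<\la_*$ is empty. This set is open, by Proposition~\ref{simple} and Lemma~\ref{ift}.

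Suppose that $I\neq\emptyset$ and let $\ep=\inf I$, so that $\ep\notin I$. Take $\ep_n\in I$ tending to $\ep$,
and junctions $(X_n,\la^{(n)})$ with $\la^{(n)}<\la_*(\ep_n)$, $a_n\le0\le b_n$ and $X_n\to Y$. Then
$b_n>0$ by Proposition~\ref{simple}, and $\la^{(n)}=\mu_1(X_n)$. Lemma~\ref{bdry} excludes
$Y\in\pa\Rb$.

So $(Y,\mu_1(Y))$ is a junction for $\ep$. Since $\la_{2,1}<\mu_1(Y)\le\la_{1,3}$, we have
$\ep>\ep_0$. Since $\ep\notin I$, we have $\mu_1(Y)=\la_*$, and so $Y=X_*$ by
Proposition~\ref{simple}. The uniqueness in Lemma~\ref{ift} now gives $\la^{(n)}=\la_*(\ep_n)$ for large
$n$, a contradiction.\hfill$\Box$

\section{Application to minimal $3$-partitions}\label{s6}
We study the compact sets
$$
\mathcal K_s=\{X\in\overline\Rb\;:\;\la_3(X)\ge s\}\,.
$$
Theorem~\ref{junc} and Lemma~\ref{local} describe them locally in $\Rb$ for $s<\la_*$. We first supply the
description near $\pa\Rb$.

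\subsection{The third eigenvalue near the boundary}
Let $\ep_0<\ep<1$. Then $\la_{2,1}$ is simple, with the eigenfunction $\phi=\sin2\alpha x\cos y$, whose nodal
line ends at $Z_\pm=(0,\pm\frac\pi2)$. The following blow-up is close to that of \cite{AFNN}. We give a proof,
because we need uniformity with respect to the direction of approach.

\begin{lemma}\label{collar}\
\begin{enumerate}
\item Each $Y\in\pa\Rb\setminus\{Z_\pm\}$ has a neighborhood in which $\la_3(X)>\la_{2,1}$ for $X\in\Rb$.
\item Write $X=(a,b)=Z_-+\rho e^{i\theta}$, $0<\theta<\pi$. There is $\delta>0$ such that, for small
$\rho$, we have $\la_3(X)>\la_{2,1}$ if $\sin\theta\le\delta$, $\la_3(X)<\la_{2,1}$ if
$|\cos\theta|\le\frac14$, and $a\,\pa_a\la_3(X)>0$ in all other cases.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $B$ be a small disk centered at $Y$. As $X\to Y$, the third eigenfunction $v$ tends to $\phi$, so it has
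no zero on $\pa B\cap\Rb$. The pole is the only interior vertex of odd degree of the nodal set. Hence this set
contains an arc $S\subset B$ from $X$ to $\pa\Rb$, and $v$ is a Dirichlet eigenfunction of $\Rb\setminus S$.
The first two eigenvalues of this domain are close to $\la_{1,1}$ and $\la_{1,2}$. The third is larger than
$\la_{2,1}$, strictly because $\phi$ does not vanish on $S$. So $\la_3(X)>\la_{2,1}$.

2. Use the variable $Z$ defined by $(x,y)=Z_-+\rho Z$. Let $\chi(Z)$ be a cutoff equal to $0$ for
$|Z|\le2$ and to $1$ for $|Z|\ge3$. Then $\chi\phi$ can be regarded as a section, and
$(\Delta+\la_{2,1})(\chi\phi)$ is uniformly bounded and supported in $\{|Z|\le3\}$. By Poincar\'e's inequality, its norm
in the dual of the form domain is $O(\rho^2)$. The other eigenvalues stay away from $\la_{2,1}$. So the
projection $v$ of $\chi\phi$ on the third eigenspace satisfies $\|\nabla(v-\chi\phi)\|=O(\rho^2)$.

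Let $\rho\to0$ and $e^{i\theta}\to\zeta$. Along subsequences, $v/(\alpha\rho^2)$ converges to a harmonic
section $\Phi$ on $\{\Im Z>0\}$, with pole $\zeta$, which vanishes on the real axis and is such that
$\Phi-\chi\Im Z^2$ has a finite Dirichlet integral. The difference of two such sections is $O(1/|Z|)$ by odd
reflection, and so it vanishes by Green's formula. Therefore
$$
\Phi=\Im\Big[(Z+\Re\zeta)\sqrt{(Z-\zeta)(Z-\bar\zeta)}\,\Big]\,.
$$

If $\zeta=\pm1$, the pole disappears and $\Phi=\Im Z^2$, which has no zero on the open half circle
$|Z-\zeta|=\frac12$. The convergence is smooth up to the ends of this half circle, and the argument of 1 gives
$\la_3(X)>\la_{2,1}$. This proves the existence of $\delta$.

For $\zeta=e^{i\theta}$ with $\sin\theta\ge\delta$, we find
$\gamma(\Phi)^2=-2i\sin\theta\,(2\cos\theta+i\sin\theta)^2$. By \eqref{der}, $\nabla\la_3(X)$ is a positive
multiple of
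$$
\big(8\sin^2\theta\cos\theta\,,\ 2\sin\theta\,(4\cos^2\theta-\sin^2\theta)\big)+o(1)\,,
$$
uniformly for these $\theta$. This gives the last assertion. The radial component of this vector is
$2\sin^2\theta\,(9\cos^2\theta-1)+o(1)$, which is negative for $|\cos\theta|\le\frac14$. Integration from
$\rho=0$ gives the remaining assertion.
\end{proof}

\subsection{Connectedness of the superlevel sets}
\begin{proposition}\label{conn}~\\
Let $\ep_0<\ep\le1$. Then $\mathcal K_s$ is connected and contains $0$ for every $s\le\la_*$. Moreover
$\la_4(X)>\la_*$ for every $X\in\overline\Rb\setminus\{0\}$.
\end{proposition}
\begin{proof}
Suppose first that $\ep<1$, and fix $X\in\overline\Rb$. Let $s$ be the largest number such that $X$ and $0$ lie in
the same component of $\mathcal K_s$. It exists, because a decreasing intersection of compact connected sets is
connected. We have to exclude $s<\min(\la_3(X),\la_*)$.

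Assume this inequality, and let $G$ be the component of $\{\la_3>s\}$ in $\overline\Rb$ which contains $0$. We claim that
$\overline G$ is relatively open in $\mathcal K_s$. It then follows that $X\in\overline G$, hence $X\in G$. A path
from $X$ to $0$ in $G$ contradicts the maximality of $s$.

To prove the claim, we need only consider the points $Y\in\overline G$ with $\la_3(Y)=s$. If $Y\in\Rb$, then $(Y,s)$
is not a junction, and $Y$ is not a local maximum of $\la_3$. By Lemma~\ref{local}, $Y$ is a regular point or a strict
local minimum. In both cases $\{\la_3>s\}$ is connected and dense in $\mathcal K_s$ within a neighborhood of $Y$,
as required.

If $Y\in\pa\Rb$, then $s=\la_{2,1}$, and $G$ contains $\Rb\cap\{y=0\}$ by \eqref{ranges} and \eqref{axis}. By
Lemma~\ref{collar}.1, $G$ then contains all points of $\Rb$ in some neighborhood of each of the two arcs of
$\pa\Rb\setminus\{Z_\pm\}$. So it contains the sectors $\sin\theta\le\delta$ of Lemma~\ref{collar}.2. Any other point
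of $\mathcal K_s\cap\Rb$ close to $Z_-$ is joined to one of these sectors by a horizontal segment on which $\la_3$
increases strictly. It therefore lies in $\overline G$. The point $Z_+$ is symmetric, and the claim is proved.

For the square, we let $\ep\uparrow1$. We use the continuity of $\la_3$ and $\la_*$, and the fact that a Hausdorff limit of
compact connected sets is connected.

Finally, suppose that $\la_4\le\la_*$ at some point other than $0$. By \eqref{star} and \eqref{center}, $\la_4$
attains its minimum $s\le\la_*$ at an interior point $X\ne0$. The pair $(X,s)$ is not a junction, by
Theorem~\ref{junc} and Proposition~\ref{simple}. Lemma~\ref{local} shows that $\la_3(X)=s$ and that $X$ is a strict
local maximum of $\la_3$. So $X$ is isolated in $\mathcal K_s$, which is impossible.
\end{proof}

\subsection{Cells are simply connected}
For an eigenvalue $\la$ we put $Q(f,g)=\int(\nabla f\cdot\nabla g-\la fg)$.

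\begin{lemma}\label{index}~\\
Let $u$ be an eigenfunction associated with the third eigenvalue $\la$ of an Aharonov-Bohm Hamiltonian with finitely many
poles of flux $\frac12$. Suppose that $\gamma(u)=0$ at each pole, and that $u$ has $\ell$ nodal domains, of which at least $\ell-1$
are relatively compact in $\Rb$. If $Q$ is negative definite on a subspace $F$ of
$\operatorname{span}(A_xu,A_yu)$, then $\ell+\dim F\le3$.
\end{lemma}
\begin{proof}
Let $u_1,\dots,u_\ell$ be the restrictions of $u$ to its nodal domains $D_i$. The form $Q$ vanishes on their span
$F_0$. Let $D_i$ be relatively compact. Then $Q(u_i,\pa_xu)=0$, because $\pa_xu$ is a solution of finite
energy. Also $Q(u_i,u\tan\alpha x)=0$, because $u\tan\alpha x$ vanishes on $\pa D_i$. So $Q(u_i,A_xu)=0$, and likewise
$Q(u_i,A_yu)=0$. Since $Q(u,\cdot)=0$, this holds for the remaining domain too.

Thus $Q\le0$ on $F_0\oplus F$, with equality only on $F_0$. An element of $F_0\oplus F$ orthogonal to the
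first two eigenfunctions lies in the eigenspace of $\la$. It therefore belongs to $F_0$, and is a multiple of $u$ by unique continuation.
\end{proof}

Note that, by the equations for $A_xu$ and $A_yu$,
\begin{equation}\label{QA}
Q(A_xu,f)=-\int V_1f\,A_xu\,,\qquad Q(A_yu,f)=-\int V_2f\,A_yu\,.
\end{equation}

\begin{lemma}\label{simply}~\\
For $\ep>\ep_0$, the cells of a minimal $3$-partition are simply connected.
\end{lemma}
\begin{proof}
By regularity, a hole of $D_1$ contains one or both of the other cells. If it contains only one, $D_2$ and $D_3$ share no
arc and the partition is bipartite. This contradicts Theorem~\ref{reg}, since the eigenfunctions of $\la_{2,1}$ have two
nodal domains. If it contains both, they are relatively compact in $\Rb$. By Theorem~\ref{magn} and \eqref{QA}, we can then apply
Lemma~\ref{index} with $\ell=3$ and $F=\mathbb RA_xu$, which is a contradiction.
\end{proof}

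\subsection{The lower bound and the case of equality}
\begin{proposition}\label{meet}~\\
Let $\ep_0<\ep\le1$. The boundary set of every minimal $3$-partition meets $\mathcal K_{\la_*}$.
\end{proposition}
\begin{proof}
If $0\in N(\mathcal D)$ there is nothing to prove. Otherwise $0\in D_2$, say. Since
$\mathcal K_{\la_*}\subset\Rb$ is connected, it is enough to show that it meets $D_1$. We use a change of sign along a
loop to detect a double eigenvalue, an idea which goes back to \cite{HL}.

By Propositions~\ref{cand} and~\ref{conn}, there is $s$ with
$\mathfrak L_3(\Rb)\le\la_*<s<\min_{\overline{D_1}}\la_4$. Choose $f_i\in C_0^\infty(D_i)$ with Rayleigh quotients less
than $s$. By Lemma~\ref{simply} there is a Jordan domain $J$ with
$\operatorname{supp}f_1\subset J\subset\overline J\subset D_1$.

Suppose that $\la_3<\la_4$ on $\overline J$. We regard sections as $K$-real functions, that is, as elements of the fixed real
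Hilbert space $L^2(\Rb;\mathbb C)$. The spaces $\mathcal E(X)$ spanned by the first three eigenfunctions of $H_X$ then form a real
vector bundle over the disk $\overline J$. This bundle is orientable.

For $X\in\pa J$, the angle $\theta_X=\arg(\cdot-X)$ has continuous branches on $J$, $D_2$ and $D_3$. The three functions
$f_ie^{i\theta_X/2}$ span a space on which the Rayleigh quotient is less than $s<\la_4(X)$. Their projections therefore form a
basis of $\mathcal E(X)$. When $X$ goes once around $\pa J$, the first function changes sign, while the other two
return to their initial values. So $\mathcal E$ is not orientable, a contradiction.

Hence $\la_3=\la_4>\la_*$ at some point of $\overline J\subset D_1$.
\end{proof}

Now let $\mathcal D$ be a minimal $3$-partition and $Y\in N(\mathcal D)\cap\mathcal K_{\la_*}$. The cells are simply connected and
do not contain $Y$. So their ground states define three sections in the form domain of $H_Y$, and
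$$
\la_*\le\la_3(Y)\le\mathfrak L_3(\Rb)\le\la_*\,.
$$
Thus $\mathfrak L_3(\Rb)=\la_*$. A nonzero combination $v$ of the three sections which is orthogonal to the first two eigenfunctions is
an eigenfunction for $\la_*$. By unique continuation none of its coefficients vanishes, so $\mathcal D$ is its nodal partition.
As $N(\mathcal D)$ has no endpoint in $\Rb$, we have $\gamma(v)=0$. Theorem~\ref{junc} gives $Y=\pm X_*$.

For $\ep<1$ the eigenvalue is simple, and $X_*\neq-X_*$. With Proposition~\ref{cand}, this proves the formula for
$\mathfrak L_3(\Rb)$ and assertion 1 of Theorem~\ref{main}.

\section{The square and the transition}\label{s7}
\subsection{The circle of minimal partitions of the square}
Let $\ep=1$. The eigenvalue $\la_*=e_2(0)$ of $H_0$ is double, and $\gamma$ vanishes on its eigenspace by
Proposition~\ref{cand} and the symmetry $x\mapsto-x$. We have just seen that every minimal partition is the nodal
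partition of an element $u$ of this space. To finish the proof of Theorem~\ref{main}.2, we show that every such $u\neq0$ has three nodal
domains. It has at most three by Courant's theorem.

The symmetry $z\mapsto-z$ acts on sections as an isometry of square $-1$, which anticommutes with $A_x$ and $A_y$. The
quadratic form $u\mapsto\int V_1\,A_xu\,A_yu$ is invariant under it, so it is a multiple of $\|u\|^2$ on the eigenspace. It
vanishes when $u$ is even in $y$, hence identically. By \eqref{QA}, $Q$ is negative definite on the two-dimensional
space spanned by $A_xu$ and $A_yu$.

If the nodal set has no cycle in the open square, the three branches issued from $0$ reach the boundary, and there are three nodal
domains. Otherwise there are at least two, and one is relatively compact. Lemma~\ref{index} excludes that there are only
two. This proves Theorem~\ref{main}.2.

We also obtain the extremal property of the center which was observed numerically in \cite{BH}.

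\begin{corollary}~\\
For the square, $\la_3(X)<\la_3(0)=\la_4(0)<\la_4(X)$ for every $X\neq0$.
\end{corollary}
\begin{proof}
The last inequality is in Proposition~\ref{conn}. Some eigenfunction of $H_0$ for $\la_*$ vanishes at $X$, so $X$ lies on the
boundary set of a minimal partition. If $\la_3(X)\ge\la_*$, the end of Section~\ref{s6} gives $X=0$.
\end{proof}

\subsection{The transition to a nodal partition}
The monotonicity in Theorem~\ref{main}.3 is Proposition~\ref{motion}. As $\ep\downarrow\ep_0$, \eqref{star} gives
$E_x(x_0)-\la_{2,1}\to0$. By \eqref{ranges} and continuity, $x_0(\ep)/\ep\to-\frac\pi2$. By Lemma~\ref{bdry}, the eigenfunction
converges to $\varphi$. The three cells are its positivity set and the two halves of its negativity set, so they converge in
measure to the three nodal domains of $\varphi$. This completes the proof of Theorem~\ref{main}.

\end{document}
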